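\documentclass[12pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[noadjust]{cite}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\wind}{wind}

\title{Discrete homotopy and the number of edges in $4$-critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_k(n)$ be the largest number of edges in a $k$-critical graph on $n$ vertices. We prove that $(1/14-o(1))n^2\le f_4(n)\le(1/8+o(1))n^2$. The upper bound replaces the constant $0.164$ of Luo, Ma, and Yang. It answers their question of whether a constant below $4/31$ is possible, and it implies that $f_4(n)<f_5(n)$ for all large $n$. The lower bound shows that Toft's 1970 construction, with about $n^2/16$ edges, is not asymptotically extremal. The upper bound combines the winding number of a $3$-coloring with a topological fact about arbitrary graphs: for all but $O(n^{11/6})$ edges $ab$, any two paths of length $3$ from $a$ to $b$ remain homotopy equivalent after $ab$ is deleted.
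\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a finite simple graph. We say that $X$ is \emph{$k$-critical} if $\chi(X)=k$ and every proper subgraph of $X$ is $(k-1)$-colorable. Write $f_k(n)$ for the largest number of edges in a $k$-critical graph on $n$ vertices.

The problem of estimating $f_k(n)$ goes back to Erd\H{o}s in 1949; see \cite{CG,JT}. The $3$-critical graphs are the odd cycles, so the first interesting case is $k=4$. Dirac \cite{Dir} found $6$-critical graphs with quadratically many edges, and Toft did the same for every $k\ge4$.

\begin{theorem}[Toft \cite{Tof}]\label{thm:toft}
As $n\to\infty$, we have $f_4(n)\ge\left(\frac1{16}-o(1)\right)n^2$ and $f_5(n)\ge\left(\frac4{31}-o(1)\right)n^2$.
\end{theorem}

Toft's $4$-critical graph is a complete bipartite graph, each side of which is joined by a perfect matching to an odd cycle of its own. Pegden \cite{Peg} obtained both constants with triangle-free graphs, but we know of no earlier construction that exceeds $1/16$ for $k=4$. In the other direction, Stiebitz \cite{Sti} proved in 1987 that $f_4(n)<n^2/4$ for large $n$. The next improvement came 35 years later.

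\begin{theorem}[Luo, Ma, and Yang \cite{LMY}]\label{thm:lmy}
For all sufficiently large $n$, we have $f_4(n)<0.164n^2$.
\end{theorem}

Luo, Ma, and Yang point out that these bounds do not even decide whether $f_4(n)<f_5(n)$ for large $n$. They close their paper by asking whether $f_4(n)\le cn^2$ for some constant $c<4/31$. Our main theorem answers this question and also improves Toft's bound.

\begin{theorem}\label{thm:main}
As $n\to\infty$, we have
\[
\frac{n^2}{14}-O(n^{9/5})\le f_4(n)\le\frac{n^2}{8}+o(n^2).
\]
\end{theorem}

\begin{corollary}\label{cor:f4f5}
For all sufficiently large $n$, we have $f_4(n)<f_5(n)$.
\end{corollary}

The two bounds in Theorem~\ref{thm:main} do not meet, so Erd\H{o}s's problem of finding the exact asymptotics of $f_4(n)$ remains open.

Our upper bound uses the idea with which Krebs and Sankar \cite{KS} classified the abelian groups that have a $3$-chromatic Cayley graph. A proper $3$-coloring gives each closed walk a winding number, and this number is unchanged when the walk is deformed across $4$-cycles. These deformations define a discrete notion of homotopy \cite{Mat,San,Wro}, which we recall in Section~\ref{sec:homotopy}. Krebs and Sankar use the winding number to rule out $3$-colorings. We apply it to colorings that are known to exist, namely those of $X-ab$, where $ab$ is an edge of a $4$-critical graph $X$.

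Call an edge $ab$ of a graph $X$ \emph{split} if there are two paths of length $3$ from $a$ to $b$ that are not homotopy equivalent in $X-ab$. (A path has no repeated vertices.) The topological input to our proof is that split edges are always scarce.

\begin{theorem}\label{thm:split}
A graph on $n$ vertices has at most $2n^{11/6}$ split edges.
\end{theorem}

If $X$ is $4$-critical and $ab$ is not split, the winding number produces a vertex $c$ whose only common neighbor with $b$ is $a$. The closest earlier result is the key lemma of \cite{LMY}. For $k=4$, it says that if $W$ lies in the common neighborhood of \emph{two} vertices, then each vertex of $W$ has a neighbor adjacent to nothing else in $W$. At the cost of discarding the split edges, we get this conclusion for the whole neighborhood of \emph{one} vertex. The upper bound then follows by sorting pairs of vertices according to their number of common neighbors.

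Section~\ref{sec:construction} contains the construction for the lower bound. In Section~\ref{sec:homotopy} we review discrete homotopy and the winding number, and we prove Theorem~\ref{thm:split}. Section~\ref{sec:obstructions} completes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:f4f5}, and Section~\ref{sec:remarks} discusses what is left open.

\section{Critical Graphs Denser Than Toft's}\label{sec:construction}

We begin with a device taken from Toft's graph. Let $Z$ be a set of at least two vertices. To \emph{guard} $Z$ is to add a new odd cycle, of length $|Z|$ or $|Z|+1$, and to join each vertex of this cycle to exactly one vertex of $Z$, in such a way that every vertex of $Z$ is used.

\begin{lemma}\label{lem:guard}
An assignment of colors from $\{0,1,2\}$ to $Z$ extends properly to the guarding cycle if and only if it is not constant.
\end{lemma}

\begin{proof}
A constant assignment leaves only two colors for an odd cycle. If the assignment is not constant, list the cycle as $v_1,\dots,v_\ell$ so that the neighbors $z_1,z_\ell\in Z$ of $v_1,v_\ell$ have different colors. Give $v_1$ the color of $z_\ell$, and color $v_2,\dots,v_\ell$ greedily in this order. Only $v_\ell$ has three previously colored neighbors, and two of them share a color.
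\end{proof}

\begin{proposition}\label{prop:construction}
For all integers $t,m\ge2$, there is a $4$-critical graph with at most $7tm^2+13t^2m$ vertices and at least $\frac12(7t^2-t)m^4$ edges.
\end{proposition}

\begin{proof}
We define a graph $X$, starting from a triangle $\omega_0\omega_1\omega_2$. For $1\le i\le3t$ and $1\le x,y\le m$, add the following vertices:
\begin{itemize}
\item $r(i,x)$, adjacent to $\omega_2$;
\item $s(i,y)$, adjacent to $\omega_1$;
\item $c(i,x,y)$, adjacent to $r(i,x)$ and $s(i,y)$;
\item $a(i,x,y)$, adjacent to $c(i,x,y)$ and $\omega_1$, provided that $i\le2t$;
\item $b(i,x,y)$, adjacent to $c(i,x,y)$ and $\omega_0$, provided that $i>t$.
\end{itemize}
Join $a(i,x,y)$ to $b(j,x',y')$ whenever both vertices exist and $i<j$. We call these the \emph{main edges}. Next, guard the set $R_i=\{r(i,x):1\le x\le m\}$ for each $i$. Finally, guard the set
\[
S_J=\{\omega_0\}\cup\{s(i,y):i\in J,\ 1\le y\le m\}
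\]
for each of the following $t+2$ index sets $J$:
\begin{equation}\label{eq:sets}
\{1,\dots,2t\},\qquad\{t+1,\dots,3t\},\qquad\{1,\dots,3t\}\setminus\{h\}\quad(t<h\le2t).
\end{equation}
The number of vertices of $X$ is at most
\[
3+6tm+7tm^2+3t(m+1)+(t+2)(3tm+2)\le7tm^2+13t^2m.
\]
The number of main edges is $\left(\binom{3t}2-2\binom t2\right)m^4=\frac12(7t^2-t)m^4$.

\emph{The graph $X$ is not $3$-colorable.} Suppose that it has a proper $3$-coloring, and name the colors so that $\omega_0,\omega_1,\omega_2$ receive $0,1,2$. Each $s(i,y)$ has color $0$ or $2$. Call $i$ \emph{active} if some $s(i,y)$ has color $2$. By Lemma~\ref{lem:guard}, every set in \eqref{eq:sets} contains an active index. Let $i$ be the least active index and $j$ the greatest. The first two sets give $i\le2t$ and $j>t$, and the remaining sets then rule out $i=j$. Choose $y,y'$ so that $s(i,y)$ and $s(j,y')$ have color $2$.

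The guarded sets $R_i$ and $R_j$ avoid color $2$, so each contains both other colors. Choose $x,x'$ so that $r(i,x)$ has color $1$ and $r(j,x')$ has color $0$. Then $c(i,x,y)$ has color $0$, which forces color $2$ on $a(i,x,y)$. Likewise $c(j,x',y')$ has color $1$, which forces color $2$ on $b(j,x',y')$. These two vertices are adjacent because $i<j$, a contradiction.

\emph{Deleting any main edge makes $X$ $3$-colorable.} Let the edge join $a(i,x,y)$ to $b(j,x',y')$, so that $i<j$, $i\le2t$, and $j>t$. Color $\omega_0,\omega_1,\omega_2$ with $0,1,2$, and continue as follows.
\begin{enumerate}[label=(\roman*)]
\item Give $s(i,y)$ and $s(j,y')$ color $2$, and all other $s$-vertices color $0$.
\item Give $r(i,x)$ color $1$ and the rest of $R_i$ color $0$. Give $r(j,x')$ color $0$ and the rest of $R_j$ color $1$. Color every other $R_h$ with $0$ and $1$, using both.
\item If a $c$-vertex is adjacent to $s(i,y)$ or $s(j,y')$, give it the color in $\{0,1\}$ not used by its $r$-neighbor. Give all other $c$-vertices color $2$.
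\item Give an $a$-vertex color $2$ if its $c$-neighbor has color $0$, and color $0$ otherwise. Give a $b$-vertex color $2$ if its $c$-neighbor has color $1$, and color $1$ otherwise.
\end{enumerate}
Each set in \eqref{eq:sets} contains $i$ or $j$. Hence no guarded set is monochromatic, and Lemma~\ref{lem:guard} extends the coloring to all the guarding cycles. By construction, a monochromatic edge must be a main edge with both ends colored $2$. The $a$-vertices of color $2$ are $a(i,x,y)$ and possibly some with first index $j$. The $b$-vertices of color $2$ are $b(j,x',y')$ and possibly some with first index $i$. The first index strictly increases from the $a$-end of a main edge to its $b$-end, so the chosen edge is the only monochromatic one.

A minimal non-$3$-colorable subgraph of $X$ is $4$-critical, and we have just shown that it contains every main edge.
\end{proof}

\begin{corollary}\label{cor:lower}
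We have $f_4(n)\ge n^2/14-O(n^{9/5})$.
\end{corollary}

\begin{proof}
Let $n$ be large, put $t=\lfloor n^{1/5}\rfloor$, and let $m$ be the largest integer with $7tm^2+13t^2m\le n-5$. Then $m=O(n^{2/5})$, and maximality gives $7tm^2=n-O(n^{4/5})$. Proposition~\ref{prop:construction} supplies a $4$-critical graph on $n_1\le n-5$ vertices with at least
\[
\frac{(7tm^2)^2}{14}\left(1-\frac1{7t}\right)=\frac{n^2}{14}-O(n^{9/5})
\]
edges.

It remains to adjust the number of vertices. The Haj\'os sum (see \cite{JT}) of two $4$-critical graphs with $n_1,n_2$ vertices and $e_1,e_2$ edges is a $4$-critical graph with $n_1+n_2-1$ vertices and $e_1+e_2-1$ edges. Odd wheels and their Haj\'os sums with $K_4$ provide $4$-critical graphs of every order $n_2\ge6$. We take $n_2=n-n_1+1$.
\end{proof}

\begin{remark}
In Toft's graph, each vertex of the dense part needs its own auxiliary vertex. Our gain comes from the indices $t<i\le2t$, where one $c$-vertex serves both an $a$-vertex and a $b$-vertex. The price is that only about half of the possible main edges within this range are present. The way the $c$-vertices are controlled by a much smaller set is in the spirit of the known critical graphs with very large independent sets \cite{Lov,Sim}.
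\end{remark}

\section{Discrete Homotopy and Split Edges}\label{sec:homotopy}

This section sets up the two tools needed for the upper bound. Both are combinatorial, and no topological background is assumed. We write $N(v)$ for the neighborhood of a vertex $v$ and $d(v)$ for its degree.

\subsection{Homotopy of walks}

We use the formulation of \cite{San,KS}.

\begin{definition}\label{def:homotopy}
Two walks in a graph $X$ are \emph{homotopy equivalent} in $X$, written $W\simeq W'$, if they are related by a finite sequence of the following moves.
\begin{itemize}
\item \emph{Substitution:} exchange a subwalk $uvw$ for $uv'w$, where $v'$ is any common neighbor of $u$ and $w$.
\item \emph{Insertion or deletion:} exchange a single vertex $u$ of the walk for $uvu$, where $v\in N(u)$, or do the reverse.
\end{itemize}
\end{definition}

These moves preserve the ends of a walk, and the relation $\simeq$ is compatible with concatenation and reversal. We will use two simple equivalences. If $v_0v_1v_2v_3$ is a walk and $v_0v_3$ is an edge, then
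\begin{equation}\label{eq:three}
v_0v_1v_2v_3\simeq v_0v_1v_0v_3\simeq v_0v_3.
\end{equation}
Consequently, every closed walk of length $4$ satisfies
\begin{equation}\label{eq:four}
v_0v_1v_2v_3v_0\simeq v_0v_3v_0\simeq v_0.
\end{equation}
By \eqref{eq:three}, all paths of length $3$ between the ends of an edge $ab$ are homotopy equivalent in $X$. The edge is split when this ceases to be true in $X-ab$.

\subsection{Counting split edges}

We first bound the number of split edges that lie opposite a fixed edge in some $4$-cycle.

\begin{lemma}\label{lem:opposite}
Let $X$ be a graph on $n$ vertices, and let $qp$ be an edge. Let $F$ be the set of split edges whose ends can be labeled $a,b$ so that $aqpb$ is a path. Then $|F|\le14n^{3/2}$.
\end{lemma}

\begin{proof}
For each $f\in F$, fix such a labeling $a_f,b_f$. Since $f$ is split, there is a path $P_f=a_fu_fv_fb_f$ that is not homotopy equivalent to $a_fqpb_f$ in $X-f$.

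Say that two members of $F$ \emph{interfere} if one of them is an edge of the path chosen for the other. Each path has three edges, so every subgraph of the interference graph has average degree at most $6$. The interference graph is therefore $7$-colorable, and it has an independent set $F'$ with $|F'|\ge|F|/7$. For $f\in F'$, consider the walk
\[
W_f=q\,a_f\,u_f\,v_f\,b_f\,p.
\]
No edge of $F$ contains $p$ or $q$, so none of these walks uses an edge of $F'$.

Fix $g\in F'$. We claim that the following hold in $X-g$:
\begin{equation}\label{eq:dichotomy}
W_f\simeq qp\quad\text{for all }f\in F'\setminus\{g\},\qquad\text{while}\qquad W_g\not\simeq qp.
\end{equation}
If $f\ne g$, then $a_fb_f$ is an edge of $X-g$, and two applications of \eqref{eq:three} give $W_f\simeq qa_fb_fp\simeq qp$. If we had $W_g\simeq qp$, then
\[
P_g\simeq a_g\,q\,a_g\,u_g\,v_g\,b_g\,p\,b_g\simeq a_g\,q\,p\,b_g,
\]
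contrary to the choice of $P_g$. This proves \eqref{eq:dichotomy}.

Let $B$ be the bipartite graph on two copies of $V(X)$ whose edges are the ordered pairs $(u_f,v_f)$ with $f\in F'$. If $(u_f,v_f)=(u_g,v_g)$, then two substitutions turn $W_f$ into $W_g$ in $X-g$, so $f=g$ by \eqref{eq:dichotomy}. Thus $B$ has exactly $|F'|$ edges.

Suppose that $B$ contains a $4$-cycle, whose edges $(u,v)$, $(u,v')$, $(u',v')$, $(u',v)$ come from $g,f_1,f_2,f_3$ respectively. Write $a_i,b_i$ for $a_{f_i},b_{f_i}$. Follow $W_{f_1}$, then the reverse of $W_{f_2}$, and then $W_{f_3}$, to obtain the walk
\[
W=q\,a_1\,u\,v'\,b_1\,p\,b_2\,v'\,u'\,a_2\,q\,a_3\,u'\,v\,b_3\,p.
\]
We work in $X-g$. By \eqref{eq:dichotomy}, we have $W\simeq qpqp\simeq qp$. On the other hand, \eqref{eq:four} contracts the closed subwalks $v'b_1pb_2v'$ and $u'a_2qa_3u'$. Applying \eqref{eq:three} and then two substitutions, we get
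\[
W\simeq q\,a_1\,u\,v'\,u'\,v\,b_3\,p\simeq q\,a_1\,u\,v\,b_3\,p\simeq W_g.
\]
This contradicts \eqref{eq:dichotomy}, so $B$ has no $4$-cycle.

We finish with the count of K\H{o}v\'ari, S\'os, and Tur\'an \cite{KST}. Any two vertices on one side of $B$ have at most one common neighbor. By convexity, the average degree $\bar d=|F'|/n$ satisfies $\bar d(\bar d-1)\le n-1$. Hence $|F'|\le n^{3/2}+n\le2n^{3/2}$, and $|F|\le14n^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $Y$ be the spanning subgraph formed by the split edges of the given graph, and suppose that $Y$ has $m>0$ edges. Two applications of the Cauchy--Schwarz inequality show that the number of closed walks $v_0v_1v_2v_3v_0$ in $Y$ is
\[
\sum_{u,w}|N_Y(u)\cap N_Y(w)|^2\ge\frac1{n^2}\Big(\sum_v d_Y(v)^2\Big)^2\ge\frac{16m^4}{n^4}.
\]
At most $2\sum_v d_Y(v)^2\le4mn$ of these walks have $v_0=v_2$ or $v_1=v_3$. Each of the others has the form $qpbaq$, where $aqpb$ is a path and $ab$ is split. There are $2m$ choices for $(q,p)$, and for each of them Lemma~\ref{lem:opposite} leaves at most $28n^{3/2}$ ordered pairs $(a,b)$. Therefore
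\[
16m^4/n^4\le4mn+56mn^{3/2}\le60mn^{3/2},
\]
which gives $m\le2n^{11/6}$.
\end{proof}

\subsection{Winding number}

Let $\varphi:V(X)\to\Z/3\Z$ be a proper coloring. Give a step from $u$ to an adjacent vertex $v$ the weight $+1$ or $-1$, whichever is congruent to $\varphi(v)-\varphi(u)$ modulo $3$. The \emph{winding number} $\wind(W,\varphi)$ of a walk $W$ is one third of the total weight of its steps. Krebs and Sankar \cite[Section 3.3]{KS} prove the next fact for closed walks. We include a proof because our walks have distinct ends.

\begin{proposition}\label{prop:wind}
If $W\simeq W'$ in $X$, then $\wind(W,\varphi)=\wind(W',\varphi)$.
\end{proposition}

\begin{proof}
The total weight of a walk $uvw$ lies in $\{-2,0,2\}$ and is congruent to $\varphi(w)-\varphi(u)$ modulo $3$. These three integers have different residues, so the weight depends only on $u$ and $w$, and it is $0$ when $u=w$. Thus no move in Definition~\ref{def:homotopy} changes the total weight.
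\end{proof}

\section{Obstructions to Density}\label{sec:obstructions}

Call a path $bac$ of length $2$ \emph{solitary} if $a$ is the only common neighbor of $b$ and $c$. We identify such a path with its reverse, and we say that it \emph{covers} the two ordered pairs $(a,b)$ and $(a,c)$. The central statement of this section is that a $4$-critical graph has solitary paths almost everywhere. Two counting lemmas, valid in every graph, then convert this into the upper bound.

\begin{theorem}\label{thm:solitary}
Let $X$ be a $4$-critical graph, and let $ab$ be an edge that is not split. Then $(a,b)$ is covered by a solitary path.
\end{theorem}

\begin{proof}
Take a proper coloring $\varphi:V(X)\to\Z/3\Z$ of $X-ab$. Since $X$ is not $3$-colorable, $a$ and $b$ have the same color, which we may take to be $0$. The colors along a path of length $3$ from $a$ to $b$ are then either $0,1,2,0$ or $0,2,1,0$. The winding number is $1$ in the first case and $-1$ in the second.

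All such paths are homotopy equivalent in $X-ab$, so by Proposition~\ref{prop:wind} at most one of the two patterns occurs. Replacing $\varphi$ by $-\varphi$ if necessary, we may assume that $0,2,1,0$ does not occur.

The vertex $a$ has a neighbor $c$ of color $2$, since otherwise recoloring $a$ with $2$ would give a proper coloring of $X$. Note that $c\ne b$. If $b$ and $c$ had a common neighbor $y\ne a$, then $acyb$ would be a path with the excluded pattern. Hence $bac$ is solitary.
\end{proof}

A solitary path covers two pairs, so one might expect to need only half as many paths as pairs. The next lemma shows that no such saving is possible. It relies on the theorem of Ruzsa and Szemer\'edi \cite{RS} that an $n$-vertex graph in which every edge lies in exactly one triangle has $o(n^2)$ edges.

\begin{lemma}\label{lem:one}
If the solitary paths of an $n$-vertex graph cover $D$ ordered pairs in total, then there are at least $D-o(n^2)$ solitary paths. The error term depends only on $n$.
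\end{lemma}

\begin{proof}
Let $\mathcal M$ be a maximal family of solitary paths, no two of which cover a common pair. Every solitary path covers one of the $2|\mathcal M|$ pairs covered by $\mathcal M$, and therefore covers at most one further pair. So there are at least $D-2|\mathcal M|$ solitary paths, and it suffices to show that $|\mathcal M|=o(n^2)$.

Take three copies $v_1,v_2,v_3$ of each vertex $v$. Write each path of $\mathcal M$ in one fixed direction as $bac$, and place a triangle on $b_1,a_2,c_3$. Let $T$ be the resulting tripartite graph. The placed triangles are edge-disjoint. Indeed, the edges $b_1a_2$ and $a_2c_3$ record the covered pairs $(a,b)$ and $(a,c)$, while the edge $b_1c_3$ determines $a$.

Now consider any triangle $b_1a_2c_3$ of $T$. Its edge $b_1c_3$ comes from a solitary path in $\mathcal M$ with ends $b$ and $c$. Its other two edges show that $a$ is a common neighbor of $b$ and $c$, so $a$ is the middle vertex of that path. Hence $T$ has no triangles besides the placed ones. Thus $T$ has $3n$ vertices and $3|\mathcal M|$ edges, each in exactly one triangle, and the Ruzsa--Szemer\'edi theorem gives $|\mathcal M|=o(n^2)$.
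\end{proof}

\begin{lemma}\label{lem:two}
In a graph with $n$ vertices and $e$ edges, at least $e-2n^{3/2}$ unordered pairs of distinct vertices have two or more common neighbors.
\end{lemma}

\begin{proof}
Repeatedly delete vertices of degree less than $\sqrt n$. This leaves a graph $Y$ with $e'\ge e-n^{3/2}$ edges in which every vertex has degree at least $\sqrt n$. All degrees and neighborhoods below refer to $Y$.

For $u\in V(Y)$, let $\sigma(u)$ be the number of vertices $v\ne u$ having at least two common neighbors with $u$. Counting the walks of length $2$ that start at $u$ gives
\[
\sum_{w\in N(u)}d(w)=\sum_{v\in V(Y)}|N(u)\cap N(v)|\le(\sigma(u)+1)d(u)+n.
\]
Divide by $d(u)$ and sum over $u$ to obtain
\[
\sum_{u}\sigma(u)\ge\sum_{uw\in E(Y)}\left(\frac{d(w)}{d(u)}+\frac{d(u)}{d(w)}\right)-n-n^{3/2}\ge2e'-2n^{3/2}\ge2e-4n^{3/2}.
\]
The left side counts each relevant pair twice.
\end{proof}

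\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Corollary~\ref{cor:lower}. For the upper bound, let $X$ be a $4$-critical graph with $n$ vertices and $e$ edges. Among the unordered pairs of distinct vertices, let $p_1$ be the number with exactly one common neighbor, and let $p_2$ be the number with at least two.

By Theorems~\ref{thm:split} and~\ref{thm:solitary}, the solitary paths cover at least $2e-4n^{11/6}$ ordered pairs. The number of solitary paths is $p_1$, so Lemma~\ref{lem:one} gives $p_1\ge2e-o(n^2)$. Lemma~\ref{lem:two} gives $p_2\ge e-2n^{3/2}$.

A pair counted by $p_1$ or $p_2$ can be an edge only if that edge lies in a triangle. Stiebitz \cite{Sti} proved that a $4$-critical graph on $n$ vertices has at most $n$ triangles, so there are at most $3n$ such edges. It follows that
\[
4e-o(n^2)\le e+p_1+p_2\le\binom n2+3n,
\]
and therefore $e\le n^2/8+o(n^2)$.
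\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:f4f5}]
Since $1/8<4/31$, this follows from Theorems~\ref{thm:toft} and~\ref{thm:main}.
\end{proof}

\section{Further Remarks}\label{sec:remarks}

\subsection{The correct constant}

The construction of Section~\ref{sec:construction} has three kinds of indices: those with only $a$-vertices, those with only $b$-vertices, and those with both. If they occur in proportions $\alpha:\beta:\gamma$, then the ratio of main edges to the square of the number of vertices tends to
\[
\frac{\alpha\beta+\alpha\gamma+\beta\gamma+\gamma^2/2}{(2\alpha+2\beta+3\gamma)^2}.
\]
The choice $1:1:0$ recovers Toft's constant $1/16$, and the maximum $1/14$ is attained at $1:1:1$. We have not found a denser construction.

\begin{question}
Is $f_4(n)=(1/14+o(1))n^2$?
\end{question}

We do not know whether $f_4(n)/n^2$ converges.

\subsection{The number of split edges}

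The exponent in Theorem~\ref{thm:split} cannot be lowered below $3/2$. Let $Y$ be a graph with $n$ vertices, $\Omega(n^{3/2})$ edges, and no $4$-cycle. Take three copies of $Y$, and join each vertex of the middle copy to its counterparts in the other two. Delete an edge $ab$ of the middle copy. The corresponding edge of the first copy then lies in no $4$-cycle, so the parity of the number of times a walk uses it is a homotopy invariant. This invariant distinguishes the two paths of length $3$ from $a$ to $b$. Hence every edge of the middle copy is split.

\begin{problem}
Determine the order of magnitude of the largest number of split edges in a graph on $n$ vertices.
\end{problem}

\subsection{Limitations of the method}

Our upper bound uses only two properties of a $4$-critical graph: it has few triangles, and almost all of its ordered edges are covered by solitary paths. These properties alone cannot give a constant below $1/9$. To see this, take a complete bipartite graph with sides $\{a_1,\dots,a_m\}$ and $\{b_1,\dots,b_m\}$, and add a vertex $c_i$ adjacent to $a_i$ and $b_i$ for each $i$. The resulting graph has $3m$ vertices, more than $m^2$ edges, and $m$ triangles. For $i\ne j$, the paths $b_ja_ic_i$ and $a_ib_jc_j$ are both solitary. Closing the gap in Theorem~\ref{thm:main} from above would therefore require more information about the colorings of $X-ab$.

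\end{document}
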